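\documentclass[reqno, 12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\mb}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\div}{\operatorname{div}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\title{On spiral blowup in supercritical wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that type I blowup for the focusing energy-supercritical wave equation in $3$ space dimensions need not be asymptotically self-similar. For all powers $p>5$ close to $5$ we construct smooth, compactly supported data whose solution blows up at a single point and is, in similarity variables, a nonconstant periodic orbit. It consists of two solitons that spiral into each other. The orbit attracts a manifold of finite codimension in $H^2\times H^1$.
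\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}
\noindent We study singularities of real-valued solutions to
\begin{equation}
\label{eq:main}
(\partial_t^2-\Delta_x)u(t,x)=|u(t,x)|^{p-1}u(t,x),\qquad x\in\R^3.
\end{equation}
The rescaling
\[ u(t,x)\mapsto \lambda^{a}u(\lambda t,\lambda x),\qquad a:=\tfrac{2}{p-1}, \]
maps solutions to solutions. It preserves the energy
\[ \int_{\R^3}\left[\tfrac12|\partial_tu|^2+\tfrac12|\nabla u|^2-\tfrac1{p+1}|u|^{p+1}\right]dx \]
if $p=5$, and the equation is called energy-supercritical if $p>5$. The simplest singular solution is the ODE blowup $[a(a+1)]^{a/2}(T-t)^{-a}$. A solution that blows up at time $T$ is of \emph{type I} if it obeys the same rate, $\|u(t,\cdot)\|_{L^\infty}\lesssim (T-t)^{-a}$.

\subsection{Similarity variables}
Place the singularity at $(t,x)=(1,0)$ and set
\[ \tau=-\log(1-t),\quad y=\frac{x}{1-t},\quad
\Psi(\tau)(y)=\begin{pmatrix}(1-t)^a u(t,x)\\ (1-t)^{a+1}\partial_tu(t,x)\end{pmatrix}. \]
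In the backward lightcone $|y|<1$, Eq.~\eqref{eq:main} becomes an autonomous system
\begin{equation}
\label{eq:sim}
\partial_\tau\Psi=\mb L\Psi+\mb N(\Psi),\qquad \mb N(\psi_1,\psi_2)=(0,|\psi_1|^{p-1}\psi_1),
\end{equation}
where $\mb L$ represents the free wave equation. Following Donninger and Sch\"orkhuber \cite{DonSch16}, we regard it as an evolution in $\mc H:=H^2\times H^1(\B^3)$, with solutions understood in the Duhamel sense. Equilibria of Eq.~\eqref{eq:sim} are called \emph{self-similar} solutions. Nonconstant periodic orbits are called \emph{discretely self-similar}.

A basic question in the classification of singularities is whether every type I blowup approaches the set of equilibria. For the semilinear heat equation this holds for all $p>1$, by the monotonicity formula of Giga and Kohn \cite{GigKoh85}. For Eq.~\eqref{eq:main} with $p<3$, Antonini and Merle \cite{AntMer01} found an analogous Lyapunov functional, and the blowup theory of Merle and Zaag rests on it. No such functional has been found for $p>5$. Nevertheless, all type I singularities known to us in this range are asymptotically self-similar. We show that the answer to the question is negative.

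\subsection{The main result}
Let $R_\vartheta$ be the rotation about the $x_3$-axis by the angle $\vartheta$, and let
\[ W(x):=\left(1+\tfrac13|x|^2\right)^{-\frac12} \]
be the ground state of the critical equation, $\Delta W+W^5=0$.

\begin{theorem}
\label{thm:main}
There is an $\eps_0>0$ such that for every $p\in(5,5+\eps_0)$ there exist $\kappa>0$ and an even, positive function $Q\in C^\infty(\R^3)$ with the following properties.
\begin{enumerate}
\item The function
\[ u_*(t,x):=(1-t)^{-a}\,Q\left(\frac{R_{\kappa\log(1-t)}\,x}{1-t}\right) \]
solves Eq.~\eqref{eq:main} on $(-\infty,1)\times\R^3$. It satisfies
\[ u_*\simeq_p(1-t+|x|)^{-a},\qquad |\partial_{t,x}^\alpha u_*|\lesssim_{p,\alpha}(1-t+|x|)^{-a-|\alpha|} \]
for all multi-indices $\alpha$.
\item The restriction of $Q$ to $\B^3$ is not invariant under $R_{\pi/2}$.
\item There are numbers $\mu,L>0$, depending on $p$, such that
\[ \sup_{x\in\R^3}\big|\mu^aQ(\mu x)-W(x-Le_1)-W(x+Le_1)\big|\to0, \]
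\[ (p-5)L\to\frac{16\sqrt3}{\pi},\qquad \frac{\kappa\mu L}{\sqrt{p-5}}\to\frac12,\qquad \kappa\to\infty \]
as $p\to5+$.
\end{enumerate}
\end{theorem}

In similarity variables the first component of $u_*$ is $Q(R_{-\kappa\tau}y)$. Thus $u_*$ gives a nonconstant orbit $\Psi_*$ of Eq.~\eqref{eq:sim} with period $\pi/\kappa$. In physical space, $u_*$ consists of two bubbles of width $\mu(1-t)$. They travel at constant speed along logarithmic spirals and revolve around each other infinitely often before they merge at $t=1$. This singularity arises from smooth data of finite energy.

\begin{corollary}
\label{cor:data}
Let $p\in(5,5+\eps_0)$. There are real-valued data in $C_c^\infty(\R^3)^2$ whose solution $u$ exists on $[0,1)\times\R^3$, equals $u_*$ for $|x|\leq2$, and is bounded for $|x|\geq2$. In particular, $u$ blows up at $t=1$ only at the origin, the blowup is of type I, and
\[ (1-t)^au(t,(1-t)y) \]
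has no limit in $\mc D'(\B^3)$ as $t\to1-$. The limits of rescalings of $u$ about $(1,0)$ are the rotations of $u_*$, and none of them is self-similar.
\end{corollary}

The same behavior occurs on a manifold of data of finite codimension, with no symmetry imposed.

\begin{theorem}
\label{thm:stab}
Let $p\in(5,5+\eps_0)$. There exist $\beta>0$ and a $C^1$ submanifold $\mc M\subset\mc H$ of finite codimension that contains $\Psi_*(0)$ such that every solution of Eq.~\eqref{eq:sim} with $\Psi(0)\in\mc M$ exists for all $\tau\geq0$ and satisfies
\[ \|\Psi(\tau)-\Psi_*(\tau)\|_{\mc H}\lesssim e^{-\beta\tau}. \]
\end{theorem}

We add a few comments.
\begin{itemize}
\item For these $p$, no functional can decrease strictly along all nonstationary solutions of Eq.~\eqref{eq:sim}. Hence there is no counterpart of the Giga--Kohn or Antonini--Merle functional, not even for positive solutions.
\item To our knowledge, $u_*$ is the first discretely self-similar blowup for the scalar focusing power wave equation that arises from smooth data. Adding dummy variables gives periodic orbits for the same $p$ in every dimension $d\geq3$.
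\item We treat only $p$ close to $5$, and we do not know whether spirals exist for all $p>5$. Our orbit is a rotating wave, so the existence of radial periodic orbits also remains open.
\item We do not compute the codimension of $\mc M$. We expect it to be positive, in line with the conjecture of \cite{BizChmTab04} that generic blowup is of ODE type.
\end{itemize}

\subsection{Related work}
For $p\leq3$, Merle and Zaag proved that noncharacteristic blowup occurs at the ODE rate \cite{MerZaa03,MerZaa05}, and in one dimension they identified the profile \cite{MerZaa07}. See \cite{Zaa26} for a recent account. For $3<p<5$, weaker monotonicity formulas give bounds on the rate \cite{HamZaa13,KilStoVis14}.

The stability of the ODE blowup in $\mc H$, for all $p>3$ and without symmetry, is due to Donninger and Sch\"orkhuber \cite{DonSch16}. Ostermann \cite{Ost24} treated all dimensions, and Kadar and Li \cite{KadLi26} treated general spacelike blowup surfaces. There are also infinitely many radial self-similar solutions \cite{BizMaiWas07,DaiDuy21}. Stability of excited profiles in finite codimension was proved in \cite{GloSch21,Kim22}. Type II blowup, which is faster than the ODE rate, occurs for $p=5$ \cite{KriSchTat09} and for supercritical powers in high dimensions \cite{Col18}. For $p=5$, a counterexample to soliton resolution with fixed profiles was announced in \cite{CheHolShe26}.

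Discrete self-similarity is known for other wave equations. It was discovered numerically in gravitational collapse by Choptuik \cite{Cho93} and established there with computer assistance in \cite{ReiTru19}. It also occurs for a defocusing system with a specially designed potential \cite{Tao16} and for an equation of wave maps type \cite{GloHilWal25}.

Several ingredients of our proof have precedents. The reduction to finitely many parameters follows the gluing method for slightly supercritical elliptic problems \cite{PinFelMus03}. Local Pohozaev identities were used to evaluate reduced equations in \cite{PenWanYan18}. The positivity of the retarded potential has been exploited since John \cite{Joh79}. A two-body problem governs the solitons in \cite{KriMarRap09}, and weak radiation fixes the speed of a slightly supercritical collapse in \cite{MerRapSze10}. The underlying picture is the decay of a binary orbit by radiation \cite{Pet64}.

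\subsection{Outline of the proof}
Write $p=5+\eps$. Two bubbles of the same sign attract each other, so they can move on a circular orbit. They then radiate and lose energy. A supercritical configuration loses energy when it is scaled down, so the radiation can be balanced by a uniform shrinking. The proof turns this into three equations for three parameters.

\begin{itemize}
\item We look for a solution that rotates with angular velocity $\Omega$ and shrinks at a rate $\mu\geq0$, with bubbles at distance $L$ from the axis. The equation for the profile is elliptic near the axis and hyperbolic far from it. We avoid the change of type by writing it as a retarded integral equation $U=\mc G(U^p)$. The operator $\mc G$ is positive and close to the Newton potential on localized sources.

\item We solve this equation up to three Lagrange multipliers, in a weighted space of continuous functions. Smoothness, also across the lightcone, follows from a second contraction argument.

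\item Local conservation laws give the multipliers to leading order. One of them fixes $L\simeq\eps^{-1}$. The second is Newton's law for the orbit and fixes the speed $L\Omega\simeq\sqrt\eps$.

\item The third is the balance of angular momentum. The radiative torque is too small to appear in our expansions, but we need only its sign. For $\mu=0$ it is given exactly by a sum of squares, which is nonzero because a binary has a quadrupole moment. For $\mu=\Omega$ the shrinking dominates and the sign is opposite. The Poincar\'e--Miranda theorem then gives a solution with $\mu>0$.
\end{itemize}

\subsection{Notation}
We write $\B^3_R(x)$ for open balls, $\B_R^3:=\B_R^3(0)$ and $\B^3:=\B^3_1$. We set $x^\perp:=(-x_2,x_1,0)$ and $\partial_\phi:=x^\perp\cdot\nabla$. The Newton potential and the retarded potential are
\[ \mc Nf(x):=\int_{\R^3}\frac{f(y)}{4\pi|x-y|}dy,\qquad
(G*h)(t,x):=\int_{\R^3}\frac{h(t-|y|,x+y)}{4\pi|y|}dy. \]
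A function on $\R^3$ is \emph{symmetric} if it is invariant under $x\mapsto-x$ and under $x_3\mapsto-x_3$. The notation $\simeq$ means that $\lesssim$ holds in both directions, and subscripts indicate dependencies of the constants.

\section{Preliminary transformations}

\subsection{Parameters}
Let $p=5+\eps$ with $\eps>0$ small. Then $a<\frac12$, $a=\frac12+O(\eps)$ and $ap=a+2$. Direct integration gives
\[ \int_{\R^3}W^5=4\pi\sqrt3,\qquad
M:=\tfrac13\int_{\R^3}|\nabla W|^2=\tfrac13\int_{\R^3}W^6=\tfrac{\sqrt3\pi^2}{4}. \]
The parameters $(L,v,\nu)$ range over the box
\[ \mc B_\eps:=[\tfrac12L_*,2L_*]\times[\tfrac14\sqrt\eps,\sqrt\eps]\times[0,1],\qquad L_*:=\frac{12\pi}{M\eps}, \]
and we put
\[ \xi:=Le_1,\qquad \Omega:=v/L,\qquad \mu:=\nu\Omega. \]
Thus $v^2\simeq L^{-1}\simeq\eps$ and $0\leq\mu\leq\Omega\simeq L^{-3/2}$.

From now on $\eps$ is sufficiently small. Unless stated otherwise, implicit constants depend neither on $\eps$ nor on the point in $\mc B_\eps$. All limits and $o$-symbols refer to $\eps\to0$ and are uniform on $\mc B_\eps$.

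We use the weights
\[ r(x):=1+\min\{|x-\xi|,|x+\xi|\},\qquad w:=r^{-1}+\mu^{1-a}r^{-a}. \]
Note that $w\simeq(1+\mu r)^{1-a}r^{-1}$, so that $w\simeq r^{-1}$ on $\B^3_{10L}$.

\subsection{Spiral extensions}
Let
\[ \ell(t):=1-\mu t,\qquad \theta(t):=\Omega\int_0^t\frac{ds}{\ell(s)}. \]
We work in the region $\{\ell>0\}$, which is all of $\R^{1+3}$ if $\mu=0$. For $f:\R^3\to\R$ and $k\in\R$ we define
\[ E_kf(t,x):=\ell(t)^{-k}f\big(\ell(t)^{-1}R_{-\theta(t)}x\big). \]
This transports each point $z$ along the curve $\gamma_z(t):=\ell(t)R_{\theta(t)}z$. The curve has constant speed, since
\[ \dot\gamma_z(t)=R_{\theta(t)}b(z),\qquad b(z):=\Omega z^\perp-\mu z. \]
In particular, $|b|\leq20v$ on $\B^3_{10L}$. Moreover,
\begin{equation}
\label{eq:dt}
\partial_tE_kf=E_{k+1}\mc A_kf,\qquad \mc A_k:=k\mu-b\cdot\nabla.
\end{equation}

Define
\[ \mc Gf(x):=(G*E_{a+2}f)(0,x). \]
The operator $\mc G$ preserves positivity and symmetry. If $\ell_0:=\ell(t_0)>0$, then the map
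\[ (t,x)\mapsto\big(t_0+\ell_0t,\ \ell_0R_{\theta(t_0)}x\big) \]
is a composition of a translation, a dilation and a rotation, and composing $E_kf$ with it gives $\ell_0^{-k}E_kf$. It follows that
\begin{equation}
\label{eq:cov}
G*E_{a+2}f=E_a\mc Gf.
\end{equation}
Suppose that $f$ is continuous and that $\mc G|f|$ is locally bounded. If $U=\mc Gf$, then $u=E_aU$ satisfies $(\partial_t^2-\Delta)u=E_{a+2}f$ in the sense of distributions. By Eq.~\eqref{eq:dt}, this means
\begin{equation}
\label{eq:profile}
\mc A_{a+1}\mc A_aU-\Delta U=f.
\end{equation}
Set $F(u):=\max\{u,0\}^p$. Since $E_{a+2}F(U)=F(E_aU)$, our goal is a positive solution of
\[ U=\mc GF(U) \]
with $\mu>0$.

\section{The linear theory}

\subsection{Bounds for the retarded potential}

\begin{lemma}
\label{lem:G}
We have
\begin{equation}
\label{eq:G}
\mc G(r^{-7/2})\lesssim w,\qquad \mc G(r^{-a-2})\lesssim r^{-a},
\end{equation}
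and, for all $R\geq1$,
\begin{equation}
\label{eq:tail}
\mc G(1_{\{r\geq R\}}w^p)\lesssim(R^{-1}+\mu^2)\,w.
\end{equation}
If $f$ is continuous and $|f|\lesssim r^{-a-2}$, then $\mc Gf$ is continuous.
\end{lemma}

\begin{proof}
By symmetry, it suffices to prove Eq.~\eqref{eq:G} with $r^{-q}$ replaced by $g(z):=(1+|z-\xi|)^{-q}$, where $q\in\{a+2,\frac72\}$. Fix $x$ and write $s=|x-y|$ and $\ell=1+\mu s$. Then
\[ E_{a+2}g(-s,y)=\ell^{q-a-2}(\ell+|\zeta|)^{-q},\qquad \zeta:=y-\gamma_\xi(-|x-y|). \]
The map $y\mapsto\zeta$ differs from the identity by a map with Lipschitz constant at most $|b(\xi)|\leq\frac12$. It is therefore bi-Lipschitz, and it sends $x$ to $\zeta_0:=x-\xi$. Hence $s\simeq|\zeta-\zeta_0|$ and
\[ \mc Gg(x)\lesssim\int_{\R^3}\frac{\ell^{q-a-2}(\ell+|\zeta|)^{-q}}{|\zeta-\zeta_0|}d\zeta. \]
If $q=a+2$, the numerator is at most $(1+|\zeta|)^{-a-2}$, and the integral is $\lesssim(1+|\zeta_0|)^{-a}$.

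Now let $q=\frac72$. In the region $|\zeta|\leq\frac12|\zeta_0|$ we have $\ell\simeq1+\mu|\zeta_0|$. This region contributes $\lesssim(1+\mu|\zeta_0|)^{1-a}|\zeta_0|^{-1}$ if $|\zeta_0|\geq1$, and $\lesssim1$ otherwise. In the complement we have $\ell\lesssim1+\mu|\zeta|$, so the numerator is
\[ \lesssim(1+|\zeta|)^{-\frac72}+\mu^{\frac32-a}(1+|\zeta|)^{-a-2}. \]
This contributes $\lesssim(1+|\zeta_0|)^{-1}+\mu^{\frac32-a}(1+|\zeta_0|)^{-a}$, and Eq.~\eqref{eq:G} follows.

Since $p(1-a)=1-a+p-3$, we have
\[ 1_{\{r\geq R\}}w^p\lesssim R^{-1}r^{-\frac72}+\mu^2\mu^{1-a}r^{-a-2}, \]
which gives Eq.~\eqref{eq:tail}. Finally, $|f|\lesssim r^{-a-2}$ implies
\begin{equation}
\label{eq:dom}
|E_{a+2}f(-|y|,x+y)|\lesssim(1+|x|+L)^{a+2}(1+|y|)^{-a-2},
\end{equation}
because $|\gamma_\xi(-|y|)|\leq L+\frac12|y|$. Continuity follows by dominated convergence.
\end{proof}

On slowly moving sources, $\mc G$ is given by the Li\'enard--Wiechert kernel.

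\begin{lemma}
\label{lem:kernel}
If $f\geq0$ is bounded, measurable, and vanishes outside $\B^3_{10L}$, then
\begin{equation}
\label{eq:kernel}
\mc Gf(x)=(1+O(v))\int_{\R^3}\frac{(1+\mu|x-z|)^{1-a}}{4\pi|x-z|}f(z)\,dz
\end{equation}
for all $x\in\R^3$. Furthermore, for every measurable $f$ with $r^4f$ bounded,
\begin{equation}
\label{eq:GN}
\|\mc Gf-\mc Nf\|_{L^\infty}\leq o(1)\,\|r^4f\|_{L^\infty}.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x$. For $|z|<10L$ the curve $\gamma_z$ has speed $O(v)$. Thus $s=|x-\gamma_z(-s)|$ has a unique solution, and $s=(1+O(v))|x-z|$. We substitute $y=\gamma_z(-s)$ in
\[ \mc Gf(x)=\int_{\R^3}\frac{E_{a+2}f(-|x-y|,y)}{4\pi|x-y|}dy. \]
With $n=(x-y)/s$ we have $ds=-n\cdot dy$, and hence
\[ (I-\dot\gamma_z\otimes n)\,dy=(1+\mu s)R_{\theta(-s)}\,dz. \]
The Jacobian is therefore $(1+\mu s)^3(1-n\cdot\dot\gamma_z)^{-1}$. This proves Eq.~\eqref{eq:kernel}.

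Let $|f|\leq r^{-4}$. For $|x|\geq10L$, both $\mc Gf(x)$ and $\mc Nf(x)$ are $O(w(x))=o(1)$. Suppose $|x|<10L$. The part of $f$ outside $\B^3_{10L}$ is $O(L^{-1/2}r^{-7/2})$ and contributes $O(L^{-1/2})$ to both terms. For the remaining part we have $\mu|x-z|=O(v)$, so Eq.~\eqref{eq:kernel} bounds the difference by $O(v)\mc N(r^{-4})=O(v)$.
\end{proof}

\subsection{The linearized problem}
Let $Z_0:=x\cdot\nabla W+\frac12W$ and $Z_j:=\partial_jW$ for $j\in\{1,2,3\}$. We use the nondegeneracy of $W$ \cite{BiaEgn91}: every solution $Z\in\dot H^1(\R^3)$ of $\Delta Z+5W^4Z=0$ is a linear combination of $Z_0,\dots,Z_3$.

Fix a radial function $\eta\in C_c^\infty(\B^3)$ with $\eta\geq0$ and $\eta\not\equiv0$. By parity, the matrix $(\int\eta Z_iZ_j)_{i,j=0}^2$ is diagonal and positive. For $j\in\{0,1,2\}$ we define the symmetric functions
\[ h_j(x):=(\eta Z_j)(x-\xi)+(\eta Z_j)(-x-\xi), \]
and we write $c\cdot h:=\sum_jc_jh_j$ for $c\in\R^3$. Set
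\[ W_\pm:=W(\cdot\mp\xi),\qquad U_0:=W_++W_-,\qquad V:=pU_0^{p-1}. \]
Then $U_0\simeq r^{-1}$ and $V\lesssim r^{-4}$. Let $\mc C$ be the space of bounded, continuous, symmetric functions with the supremum norm.

\begin{proposition}
\label{prop:linear}
For each $g\in\mc C$ there is a unique pair $(\varphi,c)\in\mc C\times\R^3$ such that
\begin{equation}
\label{eq:linear}
\varphi=\mc G(V\varphi+c\cdot h)+g,\qquad \int\varphi h_j=0,\quad j\in\{0,1,2\}.
\end{equation}
It depends linearly on $g$ and satisfies
\[ |c|\lesssim\|g\|_{L^\infty},\qquad |\varphi-g|\lesssim\|g\|_{L^\infty}\,w. \]
\end{proposition}

\begin{proof}
Consider the operator
\[ \mc T(\varphi,c):=\Big(\varphi-\mc N(V\varphi+c\cdot h),\ \big(\textstyle\int\varphi h_j\big)_{j=0}^2\Big) \]
on $\mc C\times\R^3$. The function $\psi:=\mc N(V\varphi+c\cdot h)$ satisfies
\begin{equation}
\label{eq:psi}
r|\psi|+|\nabla\psi|\lesssim\|\varphi\|_{L^\infty}+|c|.
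\end{equation}
By the Arzel\`a--Ascoli theorem, $\mc T$ is a compact perturbation of the identity. We claim that it is bounded from below, uniformly for small $\eps$.

If not, there are $\eps_n\to0$, parameters in $\mc B_{\eps_n}$, and pairs $(\varphi_n,c_n)$ of norm one with $\mc T_n(\varphi_n,c_n)\to0$. The associated functions $\psi_n$ satisfy $\|\varphi_n-\psi_n\|_{L^\infty}\to0$. By Eq.~\eqref{eq:psi} we may assume that $c_n\to c$ and that $\psi_n(\xi_n+\cdot)\to\psi$ locally uniformly. The part of the source in $\{r\geq R\}$ contributes $O(R^{-1/2})$ to $\psi_n$. The part within distance $R$ of $-\xi_n$ contributes $o(1)$ near $\xi_n$. Hence
\[ \psi=\mc N\Big(5W^4\psi+\sum_jc_j\eta Z_j\Big),\qquad \int\eta Z_j\psi=0,\quad j\in\{0,1,2\}. \]
Multiply the first equation by $5W^4Z_i$, integrate, and use $\mc N(5W^4Z_i)=Z_i$. This gives $c=0$. The function $\psi$ lies in $\dot H^1$ and is even in $x_3$, so it is a combination of $Z_0,Z_1,Z_2$. The orthogonality conditions force $\psi=0$. By symmetry and Eq.~\eqref{eq:psi}, it follows that $\|\psi_n\|_{L^\infty}\to0$, a contradiction.

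Thus $\mc T$ is invertible and its inverse is uniformly bounded. By Eq.~\eqref{eq:GN}, the same holds with $\mc G$ in place of $\mc N$. This gives a unique solution with $\|\varphi\|_{L^\infty}+|c|\lesssim\|g\|_{L^\infty}$. The pointwise bound follows from Eqs.~\eqref{eq:linear} and \eqref{eq:G}.
\end{proof}

\section{The nonlinear theory}

\subsection{The modified equation}
The correction to $U_0$ is not small compared with $w$, so we use the weaker weight
\[ \tilde w:=r^{-\frac34}+\mu^{\frac14}r^{-a}. \]
We have $w\leq(r^{-1/4}+\mu^{1/4})\tilde w$ and $\tilde w^p\lesssim r^{-7/2}+\mu^{1-a}r^{-a-2}$. By Lemma \ref{lem:G},
\begin{equation}
\label{eq:wtilde}
\mc G(\tilde w^p)\lesssim w\lesssim\tilde w.
\end{equation}
Let $\mc X$ be the space of $\varphi\in\mc C$ with $\|\varphi\|_{\mc X}:=\|\varphi/\tilde w\|_{L^\infty}<\infty$.

\begin{proposition}
\label{prop:modified}
There is a $\delta>0$, independent of $\eps$, with the following property. For every point of $\mc B_\eps$ there is a unique $(\varphi,c)\in\mc X\times\R^3$ such that $\|\varphi\|_{\mc X}\leq\delta$, $\int\varphi h_j=0$ for all $j$, and $U:=U_0+\varphi$ solves
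\begin{equation}
\label{eq:modified}
U=\mc Gf,\qquad f:=F(U)+c\cdot h.
\end{equation}
Furthermore, $\|\varphi\|_{\mc X}+|c|=o(1)$, $U\simeq w$ and $f\simeq w^p$.
\end{proposition}

\begin{proof}
Eq.~\eqref{eq:modified} is the first equation in \eqref{eq:linear} with
\[ g=g(\varphi):=e+\mc G\big(F(U_0+\varphi)-F(U_0)-V\varphi\big), \]
where
\[ e:=\mc GF(U_0)-U_0=(\mc G-\mc N)F(U_0)+\mc N\big(F(U_0)-W_+^5-W_-^5\big). \]
The function $r^4(F(U_0)-W_+^5-W_-^5)$ is $O(r^{-1})$ and tends to zero on $\{r\leq R\}$ for each $R$. It therefore tends to zero uniformly. Together with Eq.~\eqref{eq:GN}, this gives $\|e\|_{L^\infty}=o(1)$. Since also $|e|\lesssim w$, we obtain
\[ \|e\|_{\mc X}\lesssim R^{\frac34}\|e\|_{L^\infty}+R^{-\frac14}+\mu^{\frac14} \]
for every $R\geq1$. Thus $\|e\|_{\mc X}=o(1)$.

Let $\|\varphi_1\|_{\mc X},\|\varphi_2\|_{\mc X}\leq\delta\leq1$. From $|F''(u)|\lesssim|u|^{p-2}$ and $U_0\lesssim\tilde w$ we infer
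\[ |F(U_0+\varphi_1)-F(U_0+\varphi_2)-V(\varphi_1-\varphi_2)|\lesssim\delta\|\varphi_1-\varphi_2\|_{\mc X}\,\tilde w^p. \]
By Eq.~\eqref{eq:wtilde}, $g$ has Lipschitz constant $O(\delta)$ on the $\delta$-ball of $\mc X$. The solution operator of Proposition \ref{prop:linear} is uniformly bounded from $\mc X$ to $\mc X\times\R^3$. For a small fixed $\delta$, the contraction mapping principle gives existence, uniqueness, and $\|\varphi\|_{\mc X}+|c|\lesssim\|e\|_{\mc X}=o(1)$.

Now $|f|\lesssim\tilde w^p$, so $|U|\lesssim w$ by Eq.~\eqref{eq:wtilde}. The term $c\cdot h$ is $o(1)$ and supported in $\{r\leq2\}$, where $U\gtrsim1$. Hence $f\geq0$ everywhere and $f\gtrsim1$ on $\{r\leq2\}$. Eq.~\eqref{eq:kernel} yields
\begin{equation}
\label{eq:lower}
U\geq\mc G(1_{\{r\leq2\}}f)\gtrsim(1+\mu r)^{1-a}r^{-1}\simeq w,
\end{equation}
and $f\simeq w^p$ follows.
\end{proof}

In the sequel, $U$, $c$ and $f$ are those of Proposition \ref{prop:modified}.

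\subsection{The near zone}
We describe $U$ on the scales $1$ and $L$. Let
\[ \Phi:=\Phi_++\Phi_-,\qquad \Phi_\pm(y):=\frac{\sqrt3}{|y\mp e_1|}. \]

\begin{lemma}
\label{lem:near}
The function $U$ is smooth on $\B^3_{5L}$ and satisfies $|\partial^\alpha U|\lesssim_\alpha r^{-1-|\alpha|}$ there. Furthermore,
\[ U(\xi+\cdot)\to W\ \text{ in }C^1_{\mathrm{loc}}(\R^3),\qquad
LU(L\,\cdot)\to\Phi\ \text{ in }C^1_{\mathrm{loc}}(\B^3_5\setminus\{\pm e_1\}). \]
\end{lemma}

\begin{proof}
Let $|x_0|<5L$ and $r_0:=r(x_0)$, and consider $\tilde U(y):=r_0U(x_0+r_0y)$ for $|y|<\frac1{10}$. Then $\tilde U\simeq1$. Since $r_0\Omega\lesssim v$, the rescaled operator from Eq.~\eqref{eq:profile} equals $-\Delta$ plus a second order operator whose coefficients are $O(v)$ in every $C^k$. The right-hand side is $r_0^{3-p}\tilde U^p$ plus a function that is bounded in every $C^k$. Interior $W^{2,q}$ and Schauder estimates give uniform bounds for all derivatives of $\tilde U$ at $y=0$. This is the first claim.

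It now suffices to prove the two limits locally uniformly. The first follows from $\|\varphi\|_{\mc X}=o(1)$. For the second, fix $R$ and split $f$ at $r=R$. Let $y$ range over a compact subset of $\B^3_5\setminus\{\pm e_1\}$, where $w(Ly)\lesssim L^{-1}$. Eqs.~\eqref{eq:kernel} and \eqref{eq:tail} give
\[ LU(Ly)=\sum_\pm\frac{1}{4\pi|y\mp e_1|}\int_{\B^3_{R-1}}W^5+o(1)+O(R^{-1}). \]
We let $R\to\infty$ and use $\int W^5=4\pi\sqrt3$.
\end{proof}

\subsection{Global regularity}
Far from the axis, Eq.~\eqref{eq:profile} is not elliptic. There we use the smallness of the potential.

\begin{lemma}
\label{lem:smooth}
The function $u:=E_aU$ is smooth on $\{\ell>0\}$. With $\rho(t,x):=\ell(t)+\mu|x|$ and $\bar w:=E_aw$, we have
\[ |\partial_{t,x}^\alpha u|\lesssim_\alpha\rho^{-|\alpha|}\bar w. \]
\end{lemma}

\begin{proof}
Let $\chi$ be a symmetric cut-off with $0\leq\chi\leq1$ and uniformly bounded derivatives, equal to $1$ on $\{r\leq R\}$ and supported in $\{r\leq2R\}$. Put $\bar\chi:=E_0\chi$. By Eqs.~\eqref{eq:cov} and \eqref{eq:tail}, we can fix $R\geq2$ such that, for small $\eps$,
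\begin{equation}
\label{eq:half}
G*\big(p(1-\bar\chi)u^{p-1}\bar w\big)\leq\tfrac12\bar w.
\end{equation}
Define
\[ u_0:=G*E_{a+2}(\chi f),\qquad u_{n+1}:=u_0+G*\big((1-\bar\chi)u_n^p\big). \]
The function $u$ is a fixed point of this iteration, and $u_0\gtrsim\bar w$ as in Eq.~\eqref{eq:lower}. By induction, $u_0\leq u_n\leq u$. Eq.~\eqref{eq:half} then gives $0\leq u-u_n\lesssim2^{-n}\bar w$.

The weight $\rho$ does not decrease along backward lightcones:
\begin{equation}
\label{eq:rho}
\rho(t-|y|,x+y)\geq\rho(t,x).
\end{equation}
On the support of $\bar\chi$ we have $\rho\simeq\ell$. By Eq.~\eqref{eq:dt} and Lemma \ref{lem:near},
\[ |\partial^\alpha\bar\chi|\lesssim_\alpha\rho^{-|\alpha|},\qquad
|\partial^\alpha E_{a+2}(\chi f)|\lesssim_\alpha\rho^{-|\alpha|}\bar w^p. \]
We have $G*\bar w^p\lesssim\bar w$, so we may differentiate under the integral sign and obtain $|\partial^\alpha u_0|\lesssim_\alpha\rho^{-|\alpha|}\bar w$.

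Let
\[ m_{k,n}:=\max_{|\alpha|=k}\big\|\rho^k\partial^\alpha u_n/\bar w\big\|_{L^\infty}. \]
We show by induction on $k$ that $u_n\in C^k$ and $\sup_nm_{k,n}<\infty$. The case $k=0$ is known. Assume the claim for all orders below $k$, and suppose $u_n\in C^k$ with $m_{k,n}<\infty$. Since $u_n\simeq\bar w$, the chain rule gives, for $|\alpha|=k$,
\[ \big|\partial^\alpha\big((1-\bar\chi)u_n^p\big)\big|\leq\rho^{-k}\big[m_{k,n}\,p(1-\bar\chi)u^{p-1}\bar w+C_k\bar w^p\big], \]
where $C_k$ does not depend on $n$. By Eqs.~\eqref{eq:half} and \eqref{eq:rho}, we have $u_{n+1}\in C^k$ and $m_{k,n+1}\leq C_k'+\frac12m_{k,n}$. This completes the induction, and the bounds pass to the limit $u$.
\end{proof}

\begin{corollary}
\label{cor:cont}
For fixed $\eps$, the map $(L,v,\nu)\mapsto(U,c)$ is continuous from $\mc B_\eps$ to $C^1_{\mathrm{loc}}(\R^3)\times\R^3$.
\end{corollary}

\begin{proof}
Take a convergent sequence of parameters. By Lemma \ref{lem:smooth}, every subsequence has a further subsequence along which $(U,c)$ converges in $C^1_{\mathrm{loc}}\times\R^3$. The functions $\ell$ and $\theta$ depend continuously on $(\Omega,\mu)$, also at $\mu=0$. By Eq.~\eqref{eq:dom} and dominated convergence, the limit solves Eq.~\eqref{eq:modified} for the limiting parameters. Symmetry, orthogonality and the pointwise bound $|\varphi|\leq\delta\tilde w$ also pass to the limit. The claim follows from the uniqueness in Proposition \ref{prop:modified}.
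\end{proof}

\section{Choice of the parameters}

\noindent It remains to arrange that $c=0$. We test the correction $H:=c\cdot h$ against the generators of dilation, radial translation, and rotation,
\[ \Gamma_0:=(x-\xi)\cdot\nabla+\tfrac12,\qquad \Gamma_1:=L\partial_1,\qquad \Gamma_2:=\partial_\phi. \]
We write $\Gamma_j=Y_j\cdot\nabla+\sigma_j$. Fix $\chi_0\in C_c^\infty(\B^3)$ with $\chi_0=1$ on $\B^3_{1/2}$, and now let $\chi(x):=\chi_0((x-\xi)/L)$. Define
\[ I_j:=\int_{\R^3}\chi H\,\Gamma_jU,\qquad j\in\{0,1,2\}. \]
By Corollary \ref{cor:cont}, these are continuous functions on $\mc B_\eps$. By Lemma \ref{lem:near}, the functions $\Gamma_0U$, $L^{-1}\Gamma_1U$ and $L^{-1}\Gamma_2U$, translated by $\xi$, converge to $Z_0$, $Z_1$ and $Z_2$ uniformly on $\B^3$. The matrix $(\int\eta Z_iZ_j)$ is invertible, so
\begin{equation}
\label{eq:Ic}
I_0=I_1=I_2=0\quad\Longrightarrow\quad c=0.
\end{equation}

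\subsection{The balance laws}

\begin{proposition}
\label{prop:balance}
We have
\begin{align*}
I_0&=\frac{3\pi}{L}-\frac{M\eps}{4}+o(\eps),\\
I_1&=Mv^2-\frac{3\pi}{L}+o(\eps),\\
I_2&=M\nu v^2+o(\eps).
\end{align*}
\end{proposition}

\begin{proof}
Set $P:=\mc A_aU$. By Eq.~\eqref{eq:profile}, $H=\mc A_{a+1}P-\Delta U-U^p$. We treat the three terms separately. On $\B^3_L(\xi)$ we have $|Y_j|\lesssim L$ and, by Lemma \ref{lem:near},
\[ U\lesssim r^{-1},\qquad |\nabla U|\lesssim r^{-2},\qquad |P|\lesssim vr^{-2}. \]
On the support of $\nabla\chi$ we have $r\simeq L$ and $|\Gamma_jU|\lesssim L^{-1}$.

\emph{The nonlinear term.} Integration by parts gives
\[ \int\chi U^p\,\Gamma_jU=\Big(\sigma_j-\frac{\div Y_j}{p+1}\Big)\int\chi U^{p+1}+O(L^{-3}). \]
The coefficient vanishes for $j\in\{1,2\}$ and equals $\frac{\eps}{2(p+1)}$ for $j=0$. By dominated convergence, $\int\chi U^{p+1}\to3M$. Thus
\begin{equation}
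\label{eq:term1}
\int\chi U^p\,\Gamma_jU=\frac{M\eps}{4}\delta_{j0}+o(\eps).
\end{equation}

\emph{The Laplacian.} For each $j$, the symmetric part of $\nabla Y_j$ equals $\frac12\div Y_j-\sigma_j$ times the identity. Hence, for any smooth function $\psi$,
\begin{equation}
\label{eq:Poh}
\int\chi\Delta\psi\,\Gamma_j\psi=\int\Big[\tfrac12(Y_j\cdot\nabla\chi)|\nabla\psi|^2-(\nabla\chi\cdot\nabla\psi)\Gamma_j\psi\Big].
\end{equation}
Let $\tilde\Gamma_j$ be the operator $\Gamma_j$ with $L=1$, and let $q_j(\psi)$ be the right-hand side of Eq.~\eqref{eq:Poh} with $L=1$. It involves only the values of $\psi$ and $\nabla\psi$ on a compact subset of $\B^3_5\setminus\{\pm e_1\}$. By scaling and Lemma \ref{lem:near},
\[ \int\chi\Delta U\,\Gamma_jU=L^{-1}q_j\big(LU(L\,\cdot)\big)=L^{-1}\big(q_j(\Phi)+o(1)\big). \]
To compute $q_j(\Phi)$, let $\varrho$ be a smooth function supported in $\B^3_{1/4}(e_1)$, radial about $e_1$, with integral $4\pi\sqrt3$. Then $\mc N\varrho=\Phi_+$ outside this ball. Applying Eq.~\eqref{eq:Poh} to $\mc N\varrho+\Phi_-$ gives
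\[ q_j(\Phi)=-\int\varrho\,\tilde\Gamma_j\mc N\varrho-\int\varrho\,\tilde\Gamma_j\Phi_-. \]
The first integral vanishes. Indeed, apply Eq.~\eqref{eq:Poh} to $\mc N\varrho$ with a cut-off at radius $R$; the right-hand side is $O(R^{-1})$. In the second integral, $\tilde\Gamma_j\Phi_-$ is harmonic on $\B^3_{1/4}(e_1)$. By the mean value property,
\[ q_j(\Phi)=-4\pi\sqrt3\,\tilde\Gamma_j\Phi_-(e_1). \]
Since $\Phi_-(e_1)=\frac{\sqrt3}{2}$ and $\nabla\Phi_-(e_1)=-\frac{\sqrt3}{4}e_1$, we find
\begin{equation}
\label{eq:term2}
\int\chi\Delta U\,\Gamma_jU=\frac{3\pi}{L}(\delta_{j1}-\delta_{j0})+o(\eps).
\end{equation}

\emph{The time derivatives.} Let $T_j:=\int\chi\,\mc A_{a+1}P\,\Gamma_jU$. Since $\div b=-3\mu$,
\[ T_j=\int P\,\big[(a-2)\mu+b\cdot\nabla\big](\chi\Gamma_jU). \]
Write $[b,Y]:=b\cdot\nabla Y-Y\cdot\nabla b$. From $b\cdot\nabla U=a\mu U-P$ we obtain
\[ b\cdot\nabla(\Gamma_jU)=a\mu\Gamma_jU-\Gamma_jP+[b,Y_j]\cdot\nabla U. \]
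We insert this and integrate $\chi P\,\Gamma_jP$ by parts. The terms containing $\nabla\chi$ are $O(v^2/L)$, and so
\begin{align*}
T_j=\int\chi\Big[&(2a-2)\mu P\,\Gamma_jU+\big(\tfrac12\div Y_j-\sigma_j\big)P^2\\
&+P\,[b,Y_j]\cdot\nabla U\Big]+O(\eps^2).
\end{align*}
Let $b_0:=b(\xi)=(-\nu v,v,0)$. Since $b$ is linear and commutes with the rotations $R_\vartheta$,
\[ [b,Y_0]=b_0,\qquad [b,Y_1]=-b_0,\qquad [b,Y_2]=0. \]
Lemma \ref{lem:near} and dominated convergence give $\nabla U=\nabla W_++o(1)$ in $L^2(\B^3_L(\xi))$. The $L^2$ norms of $U$ and $r\nabla U$ on this ball are $O(L^{1/2})$, and $|b-b_0|\lesssim\Omega r$ there. Consequently, in $L^2(\B^3_L(\xi))$,
\begin{gather*}
P=-b_0\cdot\nabla W_++o(v),\qquad \Gamma_0U=O(L^{1/2}),\\
\Gamma_jU=L\partial_jW_++o(L),\qquad j\in\{1,2\}.
\end{gather*}
We use $\int\chi\,\partial_iW_+\partial_kW_+=M\delta_{ik}+o(1)$, $\mu L=\nu v$, and $2a=1+O(\eps)$. Up to errors $o(\eps)$, we obtain
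\begin{equation}
\label{eq:term3}
\begin{aligned}
T_0&=M|b_0|^2-M|b_0|^2=0,\\
T_1&=-M\nu^2v^2+M|b_0|^2=Mv^2,\\
T_2&=M\nu v^2.
\end{aligned}
\end{equation}
The claim follows by subtracting Eqs.~\eqref{eq:term1} and \eqref{eq:term2} from Eq.~\eqref{eq:term3}.
\end{proof}

\subsection{The radiative torque}
At $\nu=0$, Proposition \ref{prop:balance} gives no information on the sign of $I_2$. We determine it from an exact formula.

\begin{proposition}
\label{prop:torque}
If $\nu=0$, then $I_2<0$.
\end{proposition}

\begin{proof}
Here $\mu=0$, $w=r^{-1}$ and $E_aU(t,x)=U(R_{-\Omega t}x)$. Thus $f\lesssim r^{-5}$, and Lemma \ref{lem:smooth} gives $|\partial_\phi U|\lesssim\Omega^{-1}r^{-1}$. The integral of $U^p\partial_\phi U$ converges absolutely, and it vanishes because the integrand is an angular derivative. By symmetry,
\[ 2I_2=\int H\,\partial_\phi U=\int f\,\partial_\phi U. \]
For $m\in\Z$ let
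\[ f_m(x):=\frac1{2\pi}\int_0^{2\pi}e^{-im\vartheta}f(R_\vartheta x)\,d\vartheta, \]
and define $U^{(m)}$ from $U$ in the same way. Since $f_m(R_\vartheta x)=e^{im\vartheta}f_m(x)$ and
\[ U(x)=\int\frac{f(R_{\Omega|x-y|}\,y)}{4\pi|x-y|}dy, \]
we have
\[ U^{(m)}(x)=\int\frac{e^{im\Omega|x-y|}}{4\pi|x-y|}f_m(y)\,dy. \]
We apply Parseval's identity on each circle around the axis. The bounds on $f$ and $\partial_\phi U$ allow us to interchange the sum and the integral. Taking real parts yields
\begin{align*}
2I_2&=-\sum_{m\in\Z}m\,\mathrm{Im}\int U^{(m)}\overline{f_m}\\
&=-\sum_{m\in\Z}m\iint\frac{\sin(m\Omega|x-y|)}{4\pi|x-y|}f_m(y)\overline{f_m(x)}\,dy\,dx.
\end{align*}
Let $\hat f_m(k):=\int e^{-ik\cdot x}f_m(x)dx$. From $\frac{\sin(s|x|)}{|x|}=\frac{s}{4\pi}\int_{\S^2}e^{is\omega\cdot x}d\omega$ we infer
\begin{equation}
\label{eq:torque}
2I_2=-\frac{\Omega}{16\pi^2}\sum_{m\in\Z}m^2\int_{\S^2}|\hat f_m(m\Omega\omega)|^2\,d\omega.
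\end{equation}

Since $\hat f_2$ is continuous, it suffices to show that $\hat f_2(2\Omega e_1)\neq0$. Let $\phi$ be the azimuthal angle of $x$ and $J_2$ the Bessel function of order two. Its integral representation gives
\[ \hat f_2(2\Omega e_1)=-\int f(x)\,e^{-2i\phi}J_2(2\Omega|x^\perp|)\,dx. \]
We have $J_2(s)=\frac18s^2+O(s^4)$ and $|J_2(s)|\leq\min\{s^2,1\}$. Since $|x^\perp|\leq L+r$ and $Lv\geq1$,
\[ v^{-2}|J_2(2\Omega|x^\perp|)|\lesssim1+\min\{r^2L^{-2},v^{-2}\}\leq1+\frac{r}{Lv}\lesssim r. \]
The integrand, divided by $v^2$, is therefore $O(r^{-4})$. At bounded distance from $\pm\xi$ we have $e^{-2i\phi}\to1$, $v^{-2}J_2(2\Omega|x^\perp|)\to\frac12$, and $f-W_\pm^5\to0$. By dominated convergence,
\[ v^{-2}\hat f_2(2\Omega e_1)\to-\int W^5\neq0. \qedhere \]
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
We use the Poincar\'e--Miranda theorem \cite{Kul97}: a continuous map from a closed box in $\R^3$ to $\R^3$ has a zero if, for each $j$, its $j$-th component has opposite signs on the two faces where the $j$-th coordinate is extremal.

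On $\mc B_\eps$ we have $3\pi/L\in[\frac18M\eps,\frac12M\eps]$. For small $\eps$, Propositions \ref{prop:balance} and \ref{prop:torque} give
\[
\begin{array}{ll}
I_0>0\ \text{ if }L=\frac12L_*,\qquad & I_0<0\ \text{ if }L=2L_*,\\[1mm]
I_1<0\ \text{ if }v=\frac14\sqrt\eps,\qquad & I_1>0\ \text{ if }v=\sqrt\eps,\\[1mm]
I_2<0\ \text{ if }\nu=0,\qquad & I_2>0\ \text{ if }\nu=1.
\end{array}
\]
Hence $I_0$, $I_1$, $I_2$ have a common zero in $\mc B_\eps$. At this point $\nu>0$, so $\mu>0$, and $c=0$ by Eq.~\eqref{eq:Ic}. Thus $u=E_aU$ is a smooth positive solution of Eq.~\eqref{eq:main} for $t<1/\mu$.

Set
\[ \kappa:=\Omega/\mu=1/\nu,\qquad Q(y):=\mu^{-a}U(y/\mu). \]
Since $\theta(t)=-\kappa\log(1-\mu t)$, the rescaled solution $\mu^{-a}u(t/\mu,x/\mu)$ is exactly $u_*$. For fixed parameters with $\mu>0$ we have $\bar w\simeq(\ell+|x|)^{-a}$ and $\rho\simeq\ell+|x|$. Statement (1) therefore follows from $U\simeq w$ and Lemma \ref{lem:smooth}.

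By Proposition \ref{prop:balance}, the common zero satisfies
\[ L/L_*\to1,\qquad v^2/\eps\to\tfrac14,\qquad \nu\to0. \]
We have $L_*=16\sqrt3/(\pi\eps)$, $\kappa\mu L=v$ and $\|U-U_0\|_{L^\infty}=o(1)$, which proves (3). Finally, $U(\xi)\to1$ and $U(R_{\pi/2}\xi)\to0$, while $|\mu\xi|=\nu v<1$. This proves (2). \qed

\section{The Cauchy problem}

\noindent We record the identity
\begin{equation}
\label{eq:dss}
\lambda^au_*(1-\lambda(1-t),\lambda x)=u_*(t,R_{\kappa\log\lambda}\,x),\qquad\lambda>0.
\end{equation}
Since $Q$ is symmetric, it is invariant under $R_\pi$. Hence $u_*$ is invariant under this rescaling whenever $\kappa\log\lambda\in\pi\Z$.

\subsection{Proof of Corollary \ref{cor:data}}
Choose $\chi_1\in C_c^\infty(\R^3)$ with $\chi_1=1$ for $|x|\leq3$. Choose $\chi_2\in C^\infty(\R^3)$ with $\chi_2=0$ for $|x|\leq1$ and $\chi_2=1$ for $|x|\geq2$. By Theorem \ref{thm:main}, the data
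\[ \chi_1\chi_2\,(u_*,\partial_tu_*)(1-T,\cdot) \]
are bounded in $H^2\times H^1(\R^3)$, uniformly for $T\in(0,1]$. Take $T=e^{-n\pi/\kappa}\leq\frac14$ with $n\in\N$ large. By the standard local theory in $H^2\times H^1$, these data at time $1-T$ have a solution $\tilde u$ on the closed interval $[1-T,1]$. It is bounded by Sobolev embedding.

By finite speed of propagation, $\tilde u=u_*$ for $\frac94<|x|<\frac{11}4$. The function equal to $u_*$ for $|x|\leq\frac52$ and to $\tilde u$ for $|x|\geq\frac52$ is thus a solution on $[1-T,1)$. Its data $\chi_1(u_*,\partial_tu_*)(1-T,\cdot)$ are smooth and compactly supported. Rescaling it by $\lambda=T$ as in Eq.~\eqref{eq:dss} gives the desired solution $u$. The remaining assertions follow from Theorem \ref{thm:main} and Eq.~\eqref{eq:dss}. \qed

\subsection{Proof of Theorem \ref{thm:stab}}
By \cite[Proposition 3.7]{DonSch16}, the closure of $\mb L$ generates a strongly continuous semigroup $\mb S(\tau)$ on $\mc H$, and $\|\mb S(\tau)\|\leq e^{-a\tau}$ in an equivalent norm. We work with real-valued functions. The map $\mb N:\mc H\to\mc H$ is $C^1$, since $H^2(\B^3)\hookrightarrow L^\infty(\B^3)$ and $p>5$.

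Let $\tau_0:=\pi/\kappa$. The time-$\tau_0$ map $\mb P$ of Eq.~\eqref{eq:sim} is defined and $C^1$ near its fixed point $\Psi_*(0)$. Its derivative there is
\[ \mb A=\mb S(\tau_0)+\int_0^{\tau_0}\mb S(\tau_0-\sigma)\,\mb N'(\Psi_*(\sigma))\,\mb U(\sigma)\,d\sigma, \]
where $\mb U(\sigma)$ is the linearized evolution. The operator $\mb N'(\Psi_*(\sigma))$ multiplies the first component by a smooth function of $(\sigma,y)$ and places the result in the second component. The embedding $H^2(\B^3)\hookrightarrow H^1(\B^3)$ is compact. Hence the integrand maps the unit ball of $\mc H$ into one compact set for all $\sigma\in[0,\tau_0]$, and the integral is a compact operator.

It follows that the spectrum of $\mb A$ in $\{|z|>e^{-a\tau_0}\}$ consists of isolated eigenvalues of finite multiplicity. Choose $\beta\in(0,a)$ such that the circle $|z|=e^{-\beta\tau_0}$ avoids the spectrum. Let $\Pi$ be the spectral projection for the part inside this circle. Its range has finite codimension.

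We now use Irwin's argument \cite{Irw70}. Consider the space of sequences $(\mb x_n)_{n\geq0}$ in $\mc H$ with norm $\sup_ne^{\beta n\tau_0}\|\mb x_n\|$. The map
\[ (\mb x_n)_n\mapsto\Big(\big(\mb x_{n+1}+\Psi_*(0)-\mb P(\Psi_*(0)+\mb x_n)\big)_n,\ \Pi\mb x_0\Big) \]
is $C^1$ near $0$. Its derivative at $0$ is invertible: one solves the recursion forward on the range of $\Pi$ and backward from $n=\infty$ on its kernel, and both series converge by the choice of $\beta$. By the inverse function theorem, for each small $\mb f$ in the range of $\Pi$ there is a sequence with image $(0,\mb f)$, and it depends on $\mb f$ in a $C^1$ fashion.

The corresponding points $\Psi_*(0)+\mb x_0$ form a $C^1$ graph $\mc M$ over a neighborhood of $0$ in the range of $\Pi$. For data in $\mc M$ we have
\[ \|\Psi(n\tau_0)-\Psi_*(0)\|_{\mc H}\lesssim e^{-\beta n\tau_0}. \]
Lipschitz dependence on the data over one period gives the bound for all $\tau\geq0$. \qed

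\begin{thebibliography}{99}

\bibitem{AntMer01} C.~Antonini and F.~Merle, \emph{Optimal bounds on positive blow-up solutions for a semilinear wave equation}, Int. Math. Res. Not. (2001), 1141--1167.

\bibitem{BiaEgn91} G.~Bianchi and H.~Egnell, \emph{A note on the Sobolev inequality}, J. Funct. Anal. 100 (1991), 18--24.

\bibitem{BizChmTab04} P.~Bizo\'n, T.~Chmaj, and Z.~Tabor, \emph{On blowup for semilinear wave equations with a focusing nonlinearity}, Nonlinearity 17 (2004), 2187--2201.

\bibitem{BizMaiWas07} P.~Bizo\'n, D.~Maison, and A.~Wasserman, \emph{Self-similar solutions of semilinear wave equations with a focusing nonlinearity}, Nonlinearity 20 (2007), 2061--2074.

\bibitem{CheHolShe26} X.~Chen, J.~Holmer, and S.~Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.

\bibitem{Cho93} M.~W.~Choptuik, \emph{Universality and scaling in gravitational collapse of a massless scalar field}, Phys. Rev. Lett. 70 (1993), 9--12.

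\bibitem{Col18} C.~Collot, \emph{Type II blow up manifolds for the energy supercritical semilinear wave equation}, Mem. Amer. Math. Soc. 252 (2018).

\bibitem{DaiDuy21} W.~Dai and T.~Duyckaerts, \emph{Self-similar solutions of focusing semi-linear wave equations in $\R^N$}, J. Evol. Equ. 21 (2021), 4703--4750.

\bibitem{PinFelMus03} M.~del Pino, P.~Felmer, and M.~Musso, \emph{Two-bubble solutions in the super-critical Bahri--Coron's problem}, Calc. Var. Partial Differential Equations 16 (2003), 113--145.

\bibitem{DonSch16} R.~Donninger and B.~Sch\"orkhuber, \emph{On blowup in supercritical wave equations}, Comm. Math. Phys. 346 (2016), 907--943; arXiv:1411.7905.

\bibitem{GigKoh85} Y.~Giga and R.~V.~Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985), 297--319.

\bibitem{GloHilWal25} I.~Glogi\'c, D.~Hilditch, and D.~Wallauch, \emph{Existence and stability of discretely self-similar blowup for a wave maps type equation}, preprint.

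\bibitem{GloSch21} I.~Glogi\'c and B.~Sch\"orkhuber, \emph{Co-dimension one stable blowup for the supercritical cubic wave equation}, Adv. Math. 390 (2021), 107930.

\bibitem{HamZaa13} M.~A.~Hamza and H.~Zaag, \emph{Blow-up results for semilinear wave equations in the superconformal case}, Discrete Contin. Dyn. Syst. Ser. B 18 (2013), 2315--2329.

\bibitem{Irw70} M.~C.~Irwin, \emph{On the stable manifold theorem}, Bull. London Math. Soc. 2 (1970), 196--198.

\bibitem{Joh79} F.~John, \emph{Blow-up of solutions of nonlinear wave equations in three space dimensions}, Manuscripta Math. 28 (1979), 235--268.

\bibitem{KadLi26} I.~Kadar and W.~Li, \emph{Scattering and stability for ODE-type blow-up surfaces for focusing nonlinear wave equations}, arXiv:2602.02715.

\bibitem{KilStoVis14} R.~Killip, B.~Stovall, and M.~Visan, \emph{Blowup behaviour for the nonlinear Klein--Gordon equation}, Math. Ann. 358 (2014), 289--350.

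\bibitem{Kim22} J.~Kim, \emph{On self similar blow up for the energy supercritical semilinear wave equation}, arXiv:2211.13699.

\bibitem{KriMarRap09} J.~Krieger, Y.~Martel, and P.~Rapha\"el, \emph{Two-soliton solutions to the three-dimensional gravitational Hartree equation}, Comm. Pure Appl. Math. 62 (2009), 1501--1550.

\bibitem{KriSchTat09} J.~Krieger, W.~Schlag, and D.~Tataru, \emph{Slow blow-up solutions for the $H^1(\R^3)$ critical focusing semilinear wave equation}, Duke Math. J. 147 (2009), 1--53.

\bibitem{Kul97} W.~Kulpa, \emph{The Poincar\'e--Miranda theorem}, Amer. Math. Monthly 104 (1997), 545--550.

\bibitem{MerRapSze10} F.~Merle, P.~Rapha\"el, and J.~Szeftel, \emph{Stable self-similar blow-up dynamics for slightly $L^2$ super-critical NLS equations}, Geom. Funct. Anal. 20 (2010), 1028--1071.

\bibitem{MerZaa03} F.~Merle and H.~Zaag, \emph{Determination of the blow-up rate for the semilinear wave equation}, Amer. J. Math. 125 (2003), 1147--1164.

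\bibitem{MerZaa05} F.~Merle and H.~Zaag, \emph{Determination of the blow-up rate for a critical semilinear wave equation}, Math. Ann. 331 (2005), 395--416.

\bibitem{MerZaa07} F.~Merle and H.~Zaag, \emph{Existence and universality of the blow-up profile for the semilinear wave equation in one space dimension}, J. Funct. Anal. 253 (2007), 43--121.

\bibitem{Ost24} M.~Ostermann, \emph{Stable blowup for focusing semilinear wave equations in all dimensions}, arXiv:2304.08187.

\bibitem{PenWanYan18} S.~Peng, C.~Wang, and S.~Yan, \emph{Construction of solutions via local Pohozaev identities}, J. Funct. Anal. 274 (2018), 2606--2633.

\bibitem{Pet64} P.~C.~Peters, \emph{Gravitational radiation and the motion of two point masses}, Phys. Rev. 136 (1964), B1224--B1232.

\bibitem{ReiTru19} M.~Reiterer and E.~Trubowitz, \emph{Choptuik's critical spacetime exists}, Comm. Math. Phys. 368 (2019), 143--186.

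\bibitem{Tao16} T.~Tao, \emph{Finite-time blowup for a supercritical defocusing nonlinear wave system}, Anal. PDE 9 (2016), 1999--2030.

\bibitem{Zaa26} H.~Zaag, \emph{Soliton resolution at blow-up for the subconformal nonlinear wave equation}, arXiv:2609.17245.

\end{thebibliography}

\end{document}
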